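# Asymmetric periodic irrotational gravity waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical problem of steady irrotational gravity waves on deep water, without surface tension, has smooth periodic solutions with no axis of symmetry. They have three crests per period, of three different heights. Such waves also exist on water of any sufficiently large finite depth. They are obtained by rounding three consecutive corners of Stokes' extreme wave at different scales.

## 1. Introduction

General bounds for steady water waves, such as those of Kozlov and Kuznetsov [9], are designed to cover arbitrary profiles. Behind them lies the question of which profiles occur. In particular, must every periodic irrotational gravity wave be symmetric?

The best previous results are as follows.

- Symmetric waves with several crests per period were obtained by Buffoni, Dancer and Toland [4] on deep water, and by Kozlov [8] in finite depth.
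- In 1987 Zufiria [19] computed asymmetric deep-water waves with six crests per period. Okamoto [15] posed the problem of proving that asymmetric waves exist.
- Kozlov and Lokharu [10] constructed asymmetric waves with vorticity and critical layers, without establishing periodicity. Mæhlen and Svensson Seth [13] constructed asymmetric periodic solutions of the capillary-gravity Whitham equation.
- In 2026 Wang, Yan and Zhou [18] obtained the first asymmetric periodic waves for the Euler equations. Their flows are rotational and of finite depth, and the asymmetry is produced by submerged vortices.

To my knowledge, the problem for irrotational pure gravity waves has remained open. We solve it here.

### Formulation

Take gravity equal to 1. Let $\zeta=t+i\psi$, $-h<\psi<0$, be the complex potential, where $h\in(0,\infty]$. Write the complex velocity as $w=d\zeta/dz=qe^{i\theta}$, and put $p=q^3$ on the surface $\psi=0$.

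Let $\mathcal H_h$ be the Fourier multiplier $i\tanh(h\omega)$, and let $\mathcal H=\mathcal H_\infty$. Thus $a+i\mathcal Ha$ extends holomorphically to the lower half-plane. The problem takes the Levi-Civita form

$$F_h(p):=p'-3\sin\theta=0,\qquad \theta=\tfrac13\mathcal H_h\log p. \tag{1}$$

A positive periodic solution $p\in H^1$ with $|\theta|<\pi/2$ gives a water wave. Indeed, $z=\int d\zeta/w$ is injective because $\operatorname{Re}z'>0$, the surface is a graph of slope $-\tan\theta$, and $(q^2/2+\operatorname{Im}z)'=F_h(p)/(3q)=0$. The surface is real-analytic [11].

### Results

**Theorem 1.** *On deep water there are uncountably many pairwise non-similar, real-analytic, periodic irrotational gravity waves with no axis of symmetry. Each has exactly three crests per minimal period, of three different heights. The same holds for every sufficiently large finite $h$, the period in $t$ being $6\pi$.*

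This follows from a more precise statement. Let $\mu=0.714\ldots$ be the positive root of $\sqrt3\,\mu=\coth(\pi\mu/2)$. Let $p_0$ be the $2\pi$-periodic extreme wave recalled in §2.

**Theorem 2.** *There is a real constant $\kappa$ with the following property. Put $\Phi(l)=l\sin(\mu\log l+\kappa)$, and let $l_0,l_1,l_2>0$ satisfy*

$$\Phi(l_0)=\Phi(l_1)=\Phi(l_2),\qquad \Phi'(l_1)\Phi'(l_2)\ne0. \tag{2}$$

*Let $\varepsilon=e^{-2\pi n/\mu}$. For every large integer $n$ and every $h\in[2\log(1/\varepsilon),\infty]$, equation (1) has a positive $6\pi$-periodic solution with $|\theta|<\pi/4$ and exactly three crests per period. As $n\to\infty$, uniformly in $h$, these solutions converge uniformly to $p_0$, and $q^3=\varepsilon l_j(1+o(1))$ at the $j$-th crest.*

Any three zeros of $\Phi$ satisfy (2). For three consecutive zeros, the distances of the crests below the stagnation level are asymptotically in the ratio $1:\Lambda:\Lambda^2$, where $\Lambda=e^{2\pi/(3\mu)}\approx18.8$.

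### Method

The starting point is the formal theory of the almost-highest wave of Longuet-Higgins and Fox [12], whose inner equation was studied by McLeod [14]. A corner rounded at scale $\varepsilon l$ disturbs the distant flow with a complex amplitude proportional to $(\varepsilon l)^{1-i\mu}$. For three crests, symmetry forces the matching conditions into the form (2), so no interaction coefficient has to be computed.

The main work is to prove two nondegeneracy statements. Section 3 treats the rounded crest by Hardy inequalities. Sections 4 and 5 treat the extreme wave, under perturbations of three times its period, by a Rellich-type identity in the hodograph plane. Section 6 glues the two together. Beyond the cited results, the only numerical input is a few values of elementary functions.

## 2. Preliminaries

We use two known existence results for (1) with $h=\infty$.

**(K1)** There are positive even $2\pi$-periodic solutions with $p(0)$ arbitrarily small and $0<\theta<0.575$ on $(0,\pi)$. Existence is due to Keady and Norbury [7], and the bound to Amick [1]; see also [6, §2.2].

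**(K2)** There is a continuous even $2\pi$-periodic function $p_0$, with $p_0(0)=0$, which is positive, smooth and solves (1) on $(0,2\pi)$. Its angle $\theta_0$ decreases on $(0,\pi]$ from $\pi/6$ to $0$ (Plotnikov and Toland [17]; see also [3]). Moreover, $\theta_0(t)=\pi/6+O(t^{3/4})$ as $t\downarrow0$, since the first exponent in the expansion of Amick and Fraenkel [2] is $0.80\ldots$

For a solution of (1), the harmonic function $\theta$ satisfies $\theta_\psi=\sin\theta/p$ on the surface. Wherever $p\gtrsim L$, local Schauder estimates therefore give $C^{1,1/2}$ bounds on the scale $L$. Applying these and the Phragmén–Lindelöf principle to the difference between the extreme wave and the corner flow $w^3=3i\zeta/2$ gives

$$\log\frac{w_0^3}{3i\zeta/2}=O(|\zeta|^{3/4}),\qquad \frac{3w_0'}{w_0}=\frac1\zeta+O(|\zeta|^{-1/4})\qquad(\zeta\to0). \tag{3}$$

Let $\Sigma=(0,\pi)\times(-\infty,0)$. For the waves in (K1) and (K2), and for $B$ of finite energy vanishing on the vertical sides of $\Sigma$, we have Picone's inequality

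$$\int_\Sigma|\nabla B|^2\ \ge\ \int_0^\pi\frac{\sin\theta}{\theta\,p}\,B^2\,dt. \tag{4}$$

To prove it, integrate $|\nabla B|^2\ge\nabla\theta\cdot\nabla(B^2/\theta)$ for $B$ compactly supported away from the sides, and use density.

### The corner operator

Write $\|\cdot\|$ for the $L^2$ norm, and set

$$\mathcal L[p,\theta]a=pa'+3a\sin\theta-\cos\theta\,\mathcal Ha .$$

At a solution this equals $(pa)'-\cos\theta\,\mathcal Ha$, the derivative of $a\mapsto F_\infty(pe^a)$. Let $\mathcal L_c$ correspond to $p_c=\frac32|t|$ and $\theta_c=\frac\pi6\operatorname{sgn}t$ on $\mathbb R$.

Under the Mellin transform $\hat a(\beta)=\int_0^\infty a\,t^{-\beta-1}dt$, the operator $\frac2{\sqrt3}\mathcal L_c$ acts on even and odd functions, respectively, by

$$m_+=\sqrt3\,\gamma+\cot\frac{\pi\gamma}2,\qquad m_-=\sqrt3\,\gamma-\tan\frac{\pi\gamma}2,\qquad \gamma=1+\beta .$$

At a zero of either symbol, $\gamma^2$ is real. Indeed, it is an eigenvalue of $-y''$ on $(0,\pi/2)$ with $\sqrt3y'=y$ at $\pi/2$ and a Neumann or Dirichlet condition at $0$. Also, $m_+$ is odd in $\gamma$ and positive for $0<\gamma\le1.6$, while $m_-\ne0$ at $\gamma=1/2$. Hence:

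**(M)** In the strip $-2.6\le\operatorname{Re}\beta\le1/4$, the only zeros of $m_+$ are the simple zeros $\beta_0=-1+i\mu$ and $\bar\beta_0$. Neither symbol vanishes on $\operatorname{Re}\beta=-1/2$.

Plancherel's theorem now gives

$$\|a\|+\|ta'\|\le C\|\mathcal L_ca\|\qquad\text{if }a,\ ta'\in L^2(\mathbb R). \tag{5}$$

## 3. The rounded crest

**Proposition 3.** *There is a zero-free holomorphic function $W$ in the lower half-plane, smooth up to the boundary and positive on the imaginary axis, with the following properties. The boundary functions $P=|W|^3$ and $\Theta=\arg W$ satisfy*

$$P'=3\sin\Theta,\quad P(0)=1,\quad P\ge0.7|t|,\quad \Theta'(0)>0,\quad 0<\Theta\le0.575\ \text{ for }t>0.$$

*For some complex $A\ne0$, as $\zeta\to\infty$,*

$$G(\zeta):=\log\frac{W^3}{3i\zeta/2}=A(i\zeta)^{\beta_0}+\bar A(i\zeta)^{\bar\beta_0}+O(|\zeta|^{-7/4}). \tag{6}$$

*The real part of (6) may be differentiated once along the real axis.*

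**Proof.** *Step 1: existence.* Rescale the waves in (K1) to $p(0)^{-1/3}w(p(0)\zeta)$ and let $p(0)\to0$. By the local estimates, a subsequence converges in $C^1_{\rm loc}$ to a function $W$ with $P'=3\sin\Theta$ and $P(0)=1$. For $t>0$,

$$0\le\Theta\le0.575,\qquad \sin\Theta\ge0.945\,\Theta,\qquad 0\le P'\le1.64 .$$

Since $\arg W$ is bounded, it is the conjugate function of $\log|W|$:

$$\Theta(t)=\frac{2t}{3\pi}\,\mathrm{pv}\!\int_0^\infty\frac{\log P(\sigma)}{\sigma^2-t^2}\,d\sigma. \tag{7}$$

*Step 2: $P\ge0.7|t|$.* In the limit, (4) gives the scale-invariant inequality $\int|\nabla B|^2\ge0.945\int_0^\infty B^2/P$ on the quadrant.

Suppose that $P(t_1)\le0.7t_1$, and put $\tilde P(t)=P(t_1t)/t_1$. Then $\tilde P\le0.7$ on $(0,1)$ and $\tilde P\le1.64t-0.94$ on $(1,\infty)$. Take $B=t/(t^2+(1-\psi)^2)$, whose energy is $\pi/8$. On the boundary,

$$\int_0^1B^2=\int_1^\infty\frac{B^2}{t^2}=I:=\frac{\pi-2}8,\qquad \int_1^\infty\frac{B^2}t=\frac14 .$$

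Using Cauchy–Schwarz on $(1,\infty)$, we obtain the contradiction

$$\frac\pi8\ge0.945\left(\frac I{0.7}+\frac{1/16}{0.41-0.94I}\right)>0.40 .$$

In particular $\Theta\not\equiv0$. Hopf's lemma gives $\Theta>0$ for $t>0$, and (7) gives $\Theta'(0)>0$.

*Step 3: $P\ge1.03t$ for large $t$.* Integrating (7) gives

$$\frac1t\int_0^t\Theta=\frac\pi6-\frac1{3\pi}\int_0^\infty\log|1-\sigma^{-2}|\,\log\frac{P(t\sigma)}{t\sigma}\,d\sigma .$$

The positive and negative parts of the kernel both have integral $2\log(1+\sqrt2)$. The lower limit of the left side is therefore at least

$$\frac\pi6-\frac{2\log(1+\sqrt2)}{3\pi}\log\frac{1.64}{0.7}>0.364 .$$

The claim follows because $3\cdot0.945\cdot0.364>1.03$.

*Step 4: power decay.* Write $G=r+ib$ on $t>0$, so that $r=\log(P/p_c)$ and $b=3\Theta-\pi/2$. Poisson's formula for $G^2$ gives

$$\int_0^\infty\frac{r^2-b^2}{t^2+T^2}\,dt=\frac{\pi}{2T}\,G(-iT)^2\ge0 .$$

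Let $\lambda=0.96$ and $\omega_R(t)=\int_0^RT^{1-\lambda}(t^2+T^2)^{-1}dT$. Denote the norm of $L^2(\omega_R\,dt)$ by $\|\cdot\|_R$. Then $\|b\|_R\le\|r\|_R<\infty$.

The function $t^\lambda\omega_R$ is decreasing and bounded independently of $R$. Minkowski's inequality gives $\|t^{-1}\int_0^t|b|\,\|_R\le\frac2{1+\lambda}\|b\|_R$. By Step 3, $|r|\le(1+\int_0^t|b|)/(1.03t)$ for large $t$. Hence

$$\|r\|_R\le C+\frac{2}{1.96\cdot1.03}\,\|r\|_R .$$

The coefficient is less than 1. Letting $R\to\infty$ yields $\int(r^2+b^2)t^{-0.96}dt<\infty$. Since $|r'|+|b'|\le C/t$, it follows that $|r|+|b|=O(t^{-d})$ for some $d\in(0,1)$.

*Step 5: the expansion.* The equation for $P$ can be written as

$$\tfrac32(tr)'-\tfrac{\sqrt3}2b=f,\qquad f=3e^{-r}\sin\left(\tfrac\pi6+\tfrac b3\right)-\tfrac32+\tfrac32r-\tfrac{\sqrt3}2b. \tag{8}$$

Here $f=O(|\log t|)$ at $0$ and $f=O(r^2+b^2)$ at infinity. For $-d<\operatorname{Re}\beta<0$,

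$$\hat r=\frac{2\hat f}{\sqrt3\,m_+},\qquad \hat b=\tan\frac{\pi\beta}2\;\hat r .$$

The function $\hat f$ is holomorphic for $-2d<\operatorname{Re}\beta<0$, bounded on closed substrips, and square-integrable on vertical lines. Both multipliers of $\hat f$ are $O(1/|\beta|)$, with poles only at zeros of $m_+$. We may therefore shift the inversion contour.

By (M), this improves $d$ to any number below $\min(2d,1)$. After finitely many repetitions we can shift to $\operatorname{Re}\beta=-7/4$. The two residues give (6) on the real axis, and the Phragmén–Lindelöf principle gives it inside. The differentiated expansion follows from (8).

*Step 6: $A\ne0$.* If $A=0$, one more shift gives $G=O(|\zeta|^{-2.6})$. Then $\zeta^2G$ belongs to the $L^2$ Hardy class, so $\|t^2r\|=\|t^2b\|$.

Also $P-p_c\to0$, so $|r|\le(0.7t)^{-1}\int_t^\infty|b|$. Hardy's inequality gives $\|t^2r\|\le\frac{2/3}{0.7}\|t^2b\|$. Thus $r=0$, contradicting $P(0)=1$. ∎

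Put $\mathcal L_{\rm in}=\mathcal L[P,\Theta]$ and $\mathcal L_0=\mathcal L[p_0,\theta_0]$. They map the spaces

$$\mathcal X_{\rm in}=\{a:\ a,\,Pa'\in L^2(\mathbb R)\},\qquad \mathcal X_N=\{a:\ a,\,p_0a'\in L^2(\mathbb R/2\pi N\mathbb Z)\}$$

into $L^2$. In $\mathcal X_N$ the derivative is taken away from the crests $2\pi\mathbb Z$.

**Lemma 4.** *Both operators have closed range and finite-dimensional kernel. Moreover,*

$$\|a\|+\|Pa'\|\le C\|\mathcal L_{\rm in}a\|\qquad\text{if }a\in\mathcal X_{\rm in},\ a(0)=a(1)=0. \tag{9}$$

**Proof.** Cut off smoothly near each crest for $\mathcal L_0$, and near infinity for $\mathcal L_{\rm in}$. There $p/p_c-1$ and $\theta-\theta_c$ are as small as we wish, so (5) applies. On the remaining compact set, the operator controls $a'$ up to compact terms. Commutators with the cutoffs are compact, as is the localised difference between the periodic and real-line Hilbert transforms. Thus the norm of $a$ is bounded by $C\|\mathcal La\|$ plus a compact term. This proves the first assertion.

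Differentiating the family $lP((t-\delta)/l)$ gives two elements of $\ker\mathcal L_{\rm in}$:

$$a_1=P'/P,\qquad a_2=1-tP'/P .$$

Both are $O(1/|t|)$. At $0$, the functions $a_j+i\mathcal Ha_j$ equal $3i\Theta'(0)$ and $1$, respectively.

From any element $a$ of the kernel, subtract a combination of $a_1,a_2$ so that $a$ and $b=\mathcal Ha$ vanish at $0$. Then $(a+ib)/t$ is in the Hardy class, so $\|a/t\|=\|b/t\|$. But $Pa=\int_0^tb\cos\Theta$, and Hardy's inequality gives $\|a/t\|\le\frac{2/3}{0.7}\|b/t\|$. Hence $a=0$.

So $a_1,a_2$ span the kernel. Since $a_1(0)=0$, $a_2(0)=1$ and $a_1(1)>0$, estimate (9) follows. ∎

## 4. The hodograph of the extreme wave

In §§4–5 we drop the subscript from $p_0,\theta_0,w_0$, and write $w=u+iv$. Let $c=w(-i\infty)$ be the wave speed and $w_*=w(\pi)>c$ the speed at the trough. On the surface put

$$s=\sin\theta,\qquad k=-p\theta'\ge0,\qquad K=\sqrt{k^2+s^2}.$$

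Then

$$iw'=\frac{w(k+is)}p,\qquad u'=\frac{v(\cos\theta+k)}p. \tag{10}$$

**Proposition 5.** *The derivative $w'$ has no zeros in the closed lower half-plane minus the crests. With $X=(w-c)(w_*-w)$,*

$$\operatorname{Im}\big(X\overline{w'}\big)>0\qquad\text{for real }t\notin\pi\mathbb Z. \tag{11}$$

Geometrically, the vector field $X$ points out of the hodograph domain.

**Proof.** By symmetry it suffices to consider $0<t<\pi$. We apply the maximum principle in $\Sigma$ to functions that vanish on the vertical sides and at infinity and are $O(1/|\zeta|)$ at $0$. Such growth is admissible at a right-angled corner.

*Step 1: tangent circles.* The function $J=(\log q)_t-q^{-3}\sin\theta$ vanishes on $\partial\Sigma\setminus\{0\}$, and

$$\Delta J=-8q^{-3}\sin\theta\,|w'/w|^2\le0 .$$

Hence $J\ge0$. On the surface, the Cauchy–Riemann equations give

$$pk'-s\cos\theta=p^2J_\psi\le0. \tag{12}$$

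Since $KK'=k(pk'-s\cos\theta)/p$, and $K(0+)=1/2$ by (3), we have $K\le1/2$.

Put $m=q/(\cos\theta+k)$ and $R=mK$. Then $w-m=me^{i\theta}(k+is)=:Re^{i\omega}$ is a positive multiple of $iw'$. Thus the circle with centre $m$ and radius $R$ is tangent to the curve $w(t)$. By (12),

$$\frac{m'}m=\frac{s\cos\theta-pk'}{p(\cos\theta+k)}\ge0,\qquad R'=-m'\cos\omega .$$

Consequently $m-R$ and $m+R$ are nondecreasing.

*Step 2: a sharper bound for $K$.* Fix $t_1$, with corresponding values $m_1,R_1$. Since $(|w-m_1|^2)'=2u'(m-m_1)$ and $u'>0$, we have $|w-m_1|\ge R_1$ on the surface. Define

$$J_1=\frac{v\,(R_1^2-|w-m_1|^2)}{(m_1^2-R_1^2)\,q^4}=-\frac v{q^4}+\frac{\operatorname{Im}(w^{-1}-m_1w^{-2})}{m_1^2-R_1^2}.$$

Then $J-J_1$ is harmonic, nonnegative on the boundary, and zero at $t_1$. At that point, therefore,

$$pk'-s\cos\theta\le p^2\partial_\psi J_1=-\frac{2sK^2(\cos\theta+k)}{1-K^2}\le-2sK^2\cos\theta .$$

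This gives $(\log K)'\le(s^2)'$, and so

$$K\le\tfrac12e^{s^2-1/4}. \tag{13}$$

*Step 3: bounds on the speeds.* Use the disc variable $\xi=e^{-i\zeta}$. The function $Q=iw^2w'=\xi w^2w_\xi$ is bounded, with boundary values $(k+is)e^{3i\theta}$. Schwarz's lemma gives $|(w^3)_\xi|\le3/2$. Hence

$$p(t)\le3\sin(t/2). \tag{14}$$

Next, $\Xi=(1+2Q)/w^2=w^{-2}+2\xi w_\xi$ satisfies $\operatorname{Im}\Xi=2ks/q^2\ge0$ on $(0,\pi)$. Thus $\operatorname{Im}\Xi\ge0$ and $v>0$ in $\Sigma$, which corresponds to the lower half-disc. It follows that $\Xi_\xi\le0$ and $w_\xi<0$ on $-1<\xi<1$.

Put $k_*=k(\pi)$. The relations $\Xi_\xi(0)=2w_\xi(0)(1-c^{-3})\le0$ and $\Xi(-1)\ge\Xi(0)$ give

$$c\ge1,\qquad w_*^2/c^2\le1+2k_*\le2. \tag{15}$$

In particular $k_*>0$, so $w'\ne0$ at the trough. We have just seen that $w'\neq0$ on the vertical sides. Elsewhere $u_t>0$, by (10) and the maximum principle. This proves the first assertion.

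*Step 4: the case $q\ge c$.* Regard $X$ as a polynomial in $w$. The quantity in (11) has the sign of

$$\operatorname{Re}(Xe^{-i\omega})=\cos^2\tfrac\omega2\;X(m+R)-\sin^2\tfrac\omega2\;X(m-R),$$

where $0<\omega<\pi$. By Step 1 and (15),

$$c\le q\le m+R\le w_*,\qquad m-R\le w_*\frac{1-k_*}{1+k_*}\le\frac{w_*}{1+2k_*}<c .$$

Thus $X(m+R)\ge0>X(m-R)$, and (11) holds.

*Step 5: the case $x:=q/c<1$.* We first prove

$$\left(\tfrac\pi2-3\theta\right)\log\frac1x\le\theta\log\frac{18\theta}e. \tag{16}$$

The map $\sigma=\sin(\zeta/2)$ takes the half-strip $|t|<\pi$ onto the lower half-plane. Fix a surface point $\sigma_1\in(0,1)$, with values $\theta_1,p_1,x_1$. Cauchy's theorem for $\log(w/c)/\sqrt{\sigma_1^2-\sigma^2}$ gives

$$\int_0^{\sigma_1}\frac{\log(c/q)}{\sqrt{\sigma_1^2-\sigma^2}}\,d\sigma=\int_{\sigma_1}^1\frac{\theta}{\sqrt{\sigma^2-\sigma_1^2}}\,d\sigma .$$

Put $y=p_1/(3\sigma_1)\le1$. On $(0,\sigma_1)$ we have $p\le\min(p_1,3\sigma)$ by (14). The substitution $\sigma=\sigma_1\sin\tau$ shows that the left side is at least

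$$\frac\pi2\log\frac1{x_1}+\frac13\int_0^y\log\frac y\tau\,d\tau=\frac\pi2\log\frac1{x_1}+\frac y3 .$$

Since $\theta$ decreases and $c\ge1$, the right side is at most $\theta_1\log(2/\sigma_1)\le\theta_1\log(6y/x_1^3)$. Maximising $\theta_1\log6y-y/3$ over $y>0$ proves (16).

Now let $\gamma(x,\theta)=\arctan\frac{x\sin\theta}{1-x\cos\theta}$, which lies in $(0,\frac{\pi-\theta}2)$. We have

$$\arg X=\pi-\gamma(x,\theta)-\gamma(q/w_*,\theta),\qquad \omega=\theta+\tfrac\pi2-\arccos(s/K).$$

Inequality (11) says that $\cos(\arg X-\omega)>0$. By (13) and (15), it suffices to prove

$$D(x,\theta):=\theta+\gamma(x,\theta)+\gamma(0.7x,\theta)-\arccos\big(2se^{1/4-s^2}\big)>0 .$$

The function $D$ increases in $x$. It also increases in $\theta\in(0,\pi/6)$, because $\gamma_\theta>-1/2$.

Inequality (16) forces $\theta>e/18>0.15$, and gives a lower bound for $x$ that decreases with $\theta$. In each row below, the bound for $x$ comes from (16) at the right endpoint. Then $D$ is evaluated at that bound and the left endpoint.

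| range of $\theta$ | $x\ge$ | $D>$ |
|---|---|---|
| $[0.15,0.20]$ | 0.94 | 0.34 |
| $[0.20,0.25]$ | 0.85 | 0.20 |
| $[0.25,0.30]$ | 0.73 | 0.11 |
| $[0.30,0.35]$ | 0.56 | 0.02 |
| $[0.35,0.38]$ | 0.44 | 0.07 |
| $[0.38,0.41]$ | 0.30 | 0.03 |
| $[0.41,0.44]$ | 0.15 | 0.01 |
| $[0.44,\pi/6)$ | 0 | 0.01 |

This completes the proof. ∎

## 5. Nondegeneracy of the extreme wave

From now on the period is $6\pi$. Put $Z_j=6\tan\frac{\zeta-2\pi j}6$ for $j=0,1,2$. For $(\alpha,\delta)\in\mathbb C^3\times\mathbb R^3$ define

$$S=\sum_j\left[\alpha_j(iZ_j)^{\beta_0}+\bar\alpha_j(iZ_j)^{\bar\beta_0}-\frac{\delta_j}{Z_j}+\frac{i\delta_j}6\right],$$

$$E(\alpha,\delta)=(p\operatorname{Re}S)'-\cos\theta\,\operatorname{Im}S .$$

The function $S$ is real at $-i\infty$, and $E$ is computed pointwise away from the crests. The leading singularities of $S$ solve the linearised corner equation. So (3) gives $E=O(\operatorname{dist}(t,2\pi\mathbb Z)^{-1/4})$, and $E\in L^2$.

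A *linearised flow with data $(\alpha,\delta)$* is a holomorphic function

$$g=a+ib=S+\tilde a+i\mathcal H\tilde a,\qquad \tilde a\in\mathcal X_3,\qquad \mathcal L_0\tilde a=-E(\alpha,\delta).$$

Away from the crests it is smooth up to the surface, where $(pa)'=b\cos\theta$. We call a function *balanced* if $g(\zeta)+g(\zeta+2\pi)+g(\zeta+4\pi)=0$.

**Proposition 6.**

1. *A balanced linearised flow with $\alpha=0$ vanishes. In particular, $\delta=0$.*
2. *Two balanced linearised flows satisfy $\operatorname{Im}\sum_j\bar\alpha_j^{(1)}\alpha_j^{(2)}=0$.*
3. *The operator $\mathcal L_0$ is injective on $\mathcal X_3$.*

**Proof.** *Step 1: a change of unknown.* We use a form of Plotnikov's transformation [16]. Suppose that $g$ is balanced, or that its data vanish and $a$ is odd. In either case $g(-i\infty)=0$, so

$$Y=\int_{-i\infty}^\zeta\frac gw\,d\zeta,\qquad \varphi=wY=\rho+i\eta$$

are periodic and decay at depth.

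The function $(1-e^{-i\zeta})(\tilde a+i\mathcal H\tilde a)$ has boundary values in $H^1$ and vanishes at the crests. Hence $\tilde a+i\mathcal H\tilde a=O(|\zeta|^{-1/2})$ near $0$ in the closed half-plane. Together with (3), this gives

$$Y=\frac{\varphi_c+3\delta_0}w+\text{const}+O(|\zeta|^{1/6}),\qquad \varphi'=\varphi_c'+O(|\zeta|^{-2/3}), \tag{17}$$

where

$$\varphi_c=-i\big[B(i\zeta)^{i\mu}+\bar B(i\zeta)^{-i\mu}\big],\qquad B=\frac{\alpha_0}{i\mu-1/3}.$$

The analogous formulas hold at the other crests.

The linearised equation says $(q^2a)'=\operatorname{Im}(g/w)$. So $q^2a-\operatorname{Im}Y$ is constant between consecutive crests. By (17), on the two sides of a crest it equals the same constant, plus multiples of $|t|^{-1/3\pm i\mu}$, plus $o(1)$. It is therefore globally constant. Being balanced or odd, it is zero.

Thus $a=(\eta\cos\theta-\rho s)/p$. Inserting this in $\varphi'=g+\varphi w'/w$ and using (10) yields

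$$\eta_\psi=\rho'=\frac{\cos\theta+k}p\,\eta=\frac{u'}v\,\eta. \tag{18}$$

*Step 2: a Rellich identity.* Assume also that $\alpha=0$. Put $f=\eta/v$ for real $t\notin\pi\mathbb Z$. By (18), $\varphi'=fw'+ivf'$. Direct calculation gives

$$u'\operatorname{Im}X-v(\operatorname{Re}X)'=-2v^2v',\qquad \operatorname{Im}(\varphi^2w')=(\rho^2v)'-\eta^2v' .$$

Combining these three relations,

$$\operatorname{Im}\left(\frac{X\varphi'^2}{w'}-2\varphi^2w'\right)=\left(\frac{\eta^2\operatorname{Re}X}v-2\rho^2v\right)'-\frac{v^2f'^2}{|w'|^2}\operatorname{Im}\big(X\overline{w'}\big). \tag{19}$$

The function in parentheses on the left is holomorphic by Proposition 5. It decays at depth, because $X/w'$ is bounded there. By (17) it is $O(|\zeta-2\pi j|^{-2/3})$ at the crests. Its integral over a period is therefore zero.

The differentiated function on the right tends to zero at the crests, where $\rho=O(1)$, $\eta=O(q)$ and $|v|\asymp q$. It is smooth across the troughs, where $X$ vanishes and $v$ has a simple zero.

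Integrating (19) and using (11), we get $f'=0$. By analytic continuation $\varphi=C_1w+C_2$, and so $g=-C_2w'/w$. Unless $C_2=0$, this function is neither balanced nor in $L^2$. This proves assertion 1. It also shows that $\mathcal L_0$ has no odd kernel.

*Step 3: assertion 2.* Apply Green's identity to $\eta^{(1)},\eta^{(2)}$ on a period strip with small half-discs about the crests removed. By (18), the surface contributes nothing. With $i\zeta=re^{i\tau}$, (17) gives

$$\eta=-2\cosh(\mu\tau)\operatorname{Re}(Br^{i\mu})+o(1),\qquad r\eta_r=2\mu\cosh(\mu\tau)\operatorname{Im}(Br^{i\mu})+o(1).$$

In the limit, the $j$-th arc contributes $\operatorname{Im}(\bar\alpha_j^{(1)}\alpha_j^{(2)})$ times a nonzero constant independent of $j$. These contributions sum to zero.

*Step 4: assertion 3.* A kernel element splits into a balanced part, an odd $2\pi$-periodic part and an even $2\pi$-periodic part, each in the kernel. Only the last remains. Call it $a$, and put $b=\mathcal Ha$.

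Let $\chi$ be an even cutoff at $0$. By (3), $\mathcal L_c(\chi a)\in L^2\cap|t|^{3/4}L^2$; here we use that the commutator terms are smooth and odd near $0$. By (M), shifting the Mellin line to $\operatorname{Re}\beta=1/4$ gives $a,\,ta'\in|t|^{3/4}L^2$ near $0$.

Thus $a,b\in W^{1,r}$ for $1<r<4/3$, and $a(0)=0$. In particular $b$ has finite energy, equal to $\int_0^\pi ba'$. From $pa'+3as=b\cos\theta$ we obtain

$$\int_0^\pi ba'=\int_0^\pi\frac{b^2\cos\theta}p-\int_0^\pi a^2\left(\frac{9s\tan\theta}p-\frac32(\tan\theta)'\right)\le\int_0^\pi\frac{b^2\cos\theta}p .$$

Since $\sin\theta/\theta>\cos\theta$, inequality (4) forces $b=0$. Hence $a$ is constant, and $a=0$. ∎

Let $\mathcal C=(\mathcal L_0\mathcal X_3)^\perp$. Write $\mathcal C=\mathcal C_0\oplus\mathcal C_1$ for its $2\pi$-periodic and balanced parts. We claim that

$$p^{1/3},\,p^{-1/3}\in\mathcal C_0,\qquad \dim\mathcal C=3\dim\mathcal C_0, \tag{20}$$

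where infinite dimensions are allowed for the moment.

For the first claim, integration by parts and Cauchy's theorem give

$$\int q^{\pm1}\mathcal L_0a=-\operatorname{Im}\int(a+i\mathcal Ha)\,w^{\pm1}=0 .$$

For the second, complexify and write $\mathcal X_3=\bigoplus_{j=0}^2e^{ijt/3}\mathcal X_1$. Conjugation by $e^{ijt/3}$ changes $\mathcal L_0|_{\mathcal X_1}$ by a rank-one operator and a multiple of the compact map $a\mapsto pa$. The three restrictions thus have the same semi-Fredholm index, and all are injective.

## 6. Gluing

We restore the notation $p_0,\theta_0$. Let $\varepsilon=e^{-2\pi n/\mu}$, so that $\varepsilon^{i\mu}=1$. The parameters $(l,\delta)$ range over a compact subset of $(0,\infty)^3\times\mathbb R^3$, and all estimates are uniform there.

### 6.1 The approximate solution

Define

$$G_j(\zeta)=G\left(\frac{\zeta-\delta_j}{l_j}\right)+\log\left(1-\frac{\delta_j}\zeta\right),\qquad \log p=\log p_0+\sum_j\operatorname{Re}G_j(Z_j/\varepsilon).$$

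Then $\theta=\frac13\mathcal H\log p$ is given by

$$3\theta=3\theta_0+\sum_j\operatorname{Im}\big[G_j(Z_j/\varepsilon)-G_j(-6i/\varepsilon)\big].$$

**Lemma 7.** *We have $p\in H^1$ and $p\asymp\varepsilon+\operatorname{dist}(t,2\pi\mathbb Z)$. Moreover,*

$$\varepsilon^{-1}F_\infty(p)\to E(\alpha,\delta)\quad\text{in }L^2,\qquad\text{where }\alpha_j=A\,l_j^{1-i\mu}. \tag{21}$$

**Proof.** By (6), $\varepsilon^{-1}[\log(p/p_0)+3i(\theta-\theta_0)]\to S$ at each point outside $\pi\mathbb Z$, together with the derivative of the real part. This gives (21) pointwise. It remains to find a dominating function, and it suffices to consider $|t|\le\pi$.

Put $\tau=(Z_0/\varepsilon-\delta_0)/l_0$, $p_{\rm in}=\varepsilon l_0P(\tau)$ and $\theta_{\rm in}=\Theta(\tau)$. Then

$$p=p_{\rm in}e^{\rho+\rho_1},\qquad \theta=\theta_{\rm in}+\theta_0-\theta_c+O(\varepsilon). \tag{22}$$

Here $\rho=\log(2p_0/(3|Z_0|))=O(|t|^{3/4})$, $\rho'=O(|t|^{-1/4})$, and $\rho_1,\rho_1'=O(\varepsilon)$. The first two assertions follow.

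Furthermore, $F_\infty(p)=\Psi(p_{\rm in},\theta_{\rm in})+O(\varepsilon)$, where

$$\Psi(x,y)=e^\rho(3Z_0'\sin y+x\rho')-3\sin(y+\theta_0-\theta_c).$$

The equation for $p_0$ says that $\Psi(\frac32|Z_0|,\theta_c)=0$. We have $\Psi_x=O(|t|^{-1/4})$ and $\Psi_y=O(|t|^{3/4})$. By (6),

$$p_{\rm in}-\tfrac32|Z_0|=O(\varepsilon),\qquad \theta_{\rm in}-\theta_c=O(\varepsilon/|t|).$$

Thus $|F_\infty(p)|\le C\varepsilon|t|^{-1/4}$, and dominated convergence applies. ∎

### 6.2 A uniform inverse

Put $\mathcal L_\varepsilon=\mathcal L[p,\theta]$ and $\|a\|_\varepsilon=\|a\|+\|pa'\|$. With $t_j=2\pi j+\varepsilon\delta_j$, let

$$\mathcal Y=\{a\in H^1:\ a(t_j)=a(t_j+\varepsilon l_j)=0,\ j=0,1,2\}.$$

**Lemma 8.** *We have $\mathcal C_0=\operatorname{span}\{p_0^{1/3},p_0^{-1/3}\}$ and $\dim\mathcal C_1=4$. For small $\varepsilon$, the map $(a,f)\mapsto\mathcal L_\varepsilon a-f$ is an isomorphism from $\mathcal Y\times\mathcal C$ onto $L^2$, and*

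$$\|a\|_\varepsilon+\|f\|\le C\|\mathcal L_\varepsilon a-f\|,\qquad |\langle\mathcal L_\varepsilon a,f\rangle|\le o(1)\|a\|_\varepsilon\|f\|. \tag{23}$$

**Proof.** First let $f$ range over a fixed finite-dimensional subspace $\mathcal C'\subset\mathcal C$. Choose a smooth $\chi:\mathbb R\to[0,1]$, equal to $0$ below $1/3$ and to $1$ above $2/3$. On a period centred at $2\pi j$, put

$$\chi_j(t)=\chi\left(\frac{\log|t-2\pi j|}{\log\varepsilon}\right),$$

and let $\chi_*=1-\sum_j\chi_j$. Then $|p\chi_j'|\le C/|\log\varepsilon|$.

On the line, the kernel of $[\mathcal H,\chi_0]$ is bounded by

$$\frac C{|\log\varepsilon|}\,\frac{\big|\log|t/\sigma|\big|}{|t-\sigma|}.$$

Schur's test with $|t|^{-1/2}$ shows that its $L^2$ norm tends to zero. The error in exchanging the periodic and real-line transforms also tends to zero, because the support of $\chi_j$ shrinks.

Let $\mathcal L^j$ be $\mathcal L_{\rm in}$ translated to $t_j$ and rescaled by $\varepsilon l_j$. By (22), on the support of $\chi_j$ the coefficients $\log p$ and $\theta$ differ from those of $\mathcal L^j$ by $o(1)$. On the support of $\chi_*$ they differ from those of $\mathcal L_0$ by $o(1)$. Therefore, in $L^2$,

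$$\mathcal L^j(\chi_ja)=\chi_j\mathcal L_\varepsilon a+o(1)\|a\|_\varepsilon,\qquad \mathcal L_0(\chi_*a)=\chi_*\mathcal L_\varepsilon a+o(1)\|a\|_\varepsilon. \tag{24}$$

Also $\|\chi_jf\|=o(1)\|f\|$.

The rescaled estimate (9) gives $\|\chi_ja\|_\varepsilon\le C\|\mathcal L^j(\chi_ja)\|$. Since $\mathcal L_0$ is injective with closed range orthogonal to $f$,

$$\|\chi_*a\|_\varepsilon+\|f\|\le C\|\mathcal L_0(\chi_*a)-f\| .$$

Adding these estimates and absorbing the errors in (24) proves the first inequality in (23). The second follows from (24) and $\langle\mathcal L_0(\chi_*a),f\rangle=0$.

The operator $\mathcal L_\varepsilon:H^1\to L^2$ has index zero. Our injective map on $\mathcal Y\times\mathcal C'$ therefore has index $\dim\mathcal C'-6$, which must be nonpositive. So $\dim\mathcal C\le6$, and (20) gives $\dim\mathcal C=6$ and $\dim\mathcal C_0=2$. Taking $\mathcal C'=\mathcal C$ finishes the proof. ∎

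### 6.3 Reduction to four equations

On a ball $\|a\|_\varepsilon\le C\varepsilon$ we have $\|a'\|=\|\mathcal Ha'\|=O(1)$, because $p\gtrsim\varepsilon$. By interpolation, $\|a\|_\infty+\|\mathcal Ha\|_\infty=O(\varepsilon^{1/2})$. For the stated range of $h$,

$$\|\mathcal H_h-\mathcal H\|_{L^2\to L^\infty}\le Ce^{-2h/3}\le C\varepsilon^{4/3}.$$

Write $F_h(pe^a)=F_\infty(p)+\mathcal L_\varepsilon a+\mathcal N(a)$. Explicitly,

$$\begin{aligned}\mathcal N(a)={}&(F_\infty(p)+pa')(e^a-1)+3(e^a-1-a)\sin\theta\\&-3\sin\big(\tfrac13\mathcal H_h(\log p+a)\big)+3\sin\theta+\cos\theta\,\mathcal Ha .\end{aligned}$$

Thus $\|\mathcal N(0)\|=O(\varepsilon^{4/3})$, and on the ball $\mathcal N$ has Lipschitz constant $O(\varepsilon^{1/2})$ from $\|\cdot\|_\varepsilon$ to $L^2$.

Lemmas 7 and 8 and the contraction principle give $a\in\mathcal Y$ and $f\in\mathcal C$, continuous in $(l,\delta)$, such that $\tilde p=pe^a$ satisfies

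$$F_h(\tilde p)=f,\qquad \|a\|_\varepsilon=O(\varepsilon).$$

Let $\Pi$ be the orthogonal projection onto $\mathcal C_1$. By (21) and (23),

$$\varepsilon^{-1}\Pi f\to M(\alpha,\delta):=\Pi E(\alpha,\delta). \tag{25}$$

It suffices to solve $\Pi f=0$. Indeed, for every positive periodic $\tilde p\in H^1$ with associated velocity $\tilde w$, Cauchy's theorem gives

$$\int F_h(\tilde p)\,\tilde p^{\pm1/3}\,dt=\mp3\operatorname{Im}\int\tilde w^{\pm1}\,dt=0 .$$

Since $\tilde p^{\pm1/3}\to p_0^{\pm1/3}$ in $L^2$, these two identities force any remaining $f\in\mathcal C_0$ to vanish for small $\varepsilon$.

### 6.4 Proof of Theorem 2

The real-linear map $M:\mathbb C^3\times\mathbb R^3\to\mathcal C_1$ vanishes on data independent of $j$, because $E$ is then $2\pi$-periodic.

Let $V=\{y\in\mathbb R^3:\sum y_j=0\}$. Let $\mathcal K$ be the kernel of $M$ on the six-dimensional space $(V+iV)\times V$, so that $\dim\mathcal K\ge2$. For data in $\mathcal K$, the function $E$ is balanced and orthogonal to $\mathcal C$. These are therefore the data of a balanced linearised flow.

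By Proposition 6(1), $\mathcal K$ projects injectively to the $\alpha$ component. By Proposition 6(2), its image is a proper subspace of $V+iV$.

The image is invariant under all permutations of the indices, because the problem is invariant under translation by $2\pi$ and reflection. The representation $V$ of the permutation group is absolutely irreducible. Hence the image is $\alpha_*V$ for some complex $\alpha_*$ with $|\alpha_*|=1$.

It follows that $M$ has rank four. On $\mathbb C^3\times V$, up to an isomorphism of its target, it is therefore the map

$$(\alpha,\delta)\mapsto\Big(\operatorname{Im}\bar\alpha_*(\alpha_1-\alpha_0),\ \operatorname{Im}\bar\alpha_*(\alpha_2-\alpha_0),\ \delta-T\alpha\Big)$$

for some real-linear $T:\mathbb C^3\to V$.

Put $\kappa=-\arg(\bar\alpha_*A)$. For $\alpha_j=Al_j^{1-i\mu}$ we have $\operatorname{Im}(\bar\alpha_*\alpha_j)=-|A|\Phi(l_j)$. Since $A\ne0$, the limiting equations are

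$$\Phi(l_1)=\Phi(l_0),\qquad \Phi(l_2)=\Phi(l_0),\qquad \delta=T\alpha .$$

Fix $l_0$. Condition (2) provides a nondegenerate zero in the unknowns $(l_1,l_2,\delta)\in\mathbb R^2\times V$. By (25) and Brouwer degree, $\Pi f$ has zeros converging to it. The corresponding $\tilde p$ solve (1) and converge uniformly to $p_0$.

It remains to count the crests. The angle $\tilde\theta$ of the solution differs uniformly from $\theta$ by $o(1)$. By (22), $|\tilde\theta|<\pi/4$ for large $n$. Formula (22) and the local Schauder estimates also give three facts:

- $\tilde\theta(t_j+\varepsilon l_j\tau)\to\Theta(\tau)$ in $C^1_{\rm loc}(\mathbb R)$.
- $\tilde\theta\to\theta_0$ in $C^1_{\rm loc}(\mathbb R\setminus2\pi\mathbb Z)$.
- For $L$ large and fixed, $|\tilde\theta|$ is close to $\pi/6$ on $L\varepsilon\le|t-2\pi j|\le1/L$.

The function $\Theta$ has a single zero, which is simple. The same is true of $\theta_0$ on $(0,2\pi)$, because $k_*>0$. So the wave has exactly three crests and three troughs per period. At the $j$-th crest, $\tilde p=\varepsilon l_j(P(0)+o(1))$. ∎

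### 6.5 Proof of Theorem 1

Take three distinct zeros $l_0,l_1,l_2$ of $\Phi$, and fix $n$ large. By Bernoulli's law, the three crests have different heights.

A reflection of the profile would reverse the cyclic order of the crests, and so would exchange two of them. A shorter period would permute them cyclically. Both are impossible.

Finally, let $l_0$ vary over a short closed interval, chosen before $n$. The degree in §6.4 remains nonzero. The Leray–Schauder continuation principle [5] gives a connected set of solutions covering this interval, all with three distinct crest heights.

Along this set the speed at the crest near $0$ is continuous, and by Theorem 2 it is nonconstant. Gravity and the minimal period in $t$ fix the scale, so these solutions include uncountably many non-similar waves. ∎

The theorems leave open whether asymmetric irrotational gravity waves exist at every finite depth, and whether fewer than three crests are possible.
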